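\documentclass[10pt]{amsart}
\usepackage[left=3.5cm,right=3.5cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{question}[theorem]{Question}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\gon}{gon}
\DeclareMathOperator{\mult}{mult}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\ord}{ord}

\title[Seshadri constants of Jacobians]{Seshadri constants of Jacobians, correspondences and gonality}
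\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $C$ be a smooth complex projective curve of genus at least two. The surface $C-C$ gives an upper bound for the Seshadri constant of the Jacobian of $C$, which depends only on the nef cone of $C\times C$. We prove that, for every curve, this bound is correct up to an absolute factor, and that it is exact once the genus is large compared with the Seshadri constant. We deduce a converse to Lazarsfeld's gonality inequality and a characterization of the Jacobians with bounded Seshadri constant. We also obtain a lower bound which is exponential in the hyperbolic injectivity radius of the curve.
\end{abstract}

\maketitle

\section{Introduction}

This article concerns the Seshadri constant $\eps(\theta)$ of the polarized Jacobian $(J,\theta)$ of an arbitrary smooth complex projective curve $C$ of genus $g\geq2$. By work of Alvarado \cite{Alv24}, this number governs the asymptotic behaviour of the jets-separation thresholds and of the higher Gauss-Wahl maps of $J$. It also controls Gauss-Wahl maps on $C$ itself \cite{Alv26}. We want to know which geometry of $C$ it measures.

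Lazarsfeld \cite{Laz} proved that
\begin{equation}\label{laz}
\eps(\theta)\leq\sqrt g\qquad\text{and}\qquad \eps(\theta)\leq\frac{gk}{g+k-1},\quad k=\gon(C).
\end{equation}
In the opposite direction, the known results for arbitrary curves concern the values up to two. After work of Steffens \cite{St}, Bauer-Szemberg \cite{BSz} and Kong \cite{Kong}, Debarre \cite[Theorem 7]{Deb} showed that for $g\geq5$ one has $\eps(\theta)=2g/(g+1)$ if $C$ is hyperelliptic, $\eps(\theta)\geq2$ otherwise, and $\eps(\theta)>2$ unless $C$ is hyperelliptic or bielliptic. Recently Grushevsky-Shatsila \cite{GS} proved that $\eps(\theta)<2$ characterizes hyperelliptic Jacobians among all indecomposable principally polarized abelian varieties of dimension at least four. There is also a lower bound in terms of the shortest period \cite{Laz}, but by Buser-Sarnak \cite{BuS} it is at most of order $\log g$ for a Jacobian. Here we treat all values of $\eps(\theta)$ and all curves.

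To state the results, let $\delta:C\times C\to J$ be the difference map, $\Delta$ the diagonal, and $F$ the sum of a fibre of each projection. We call
$$\eps_\Delta(C):=\sup\{s\in\mathbb R:\ \delta^*\theta-s\Delta\ \text{is nef}\}$$
the \emph{diagonal constant} of $C$. As $\delta^*\theta\equiv(g-1)F+\Delta$, we have
\begin{equation}\label{formula}
\eps_\Delta(C)=1+\inf_D\frac{(g-1)(D\cdot F)}{D\cdot\Delta},
\end{equation}
where $D\neq\Delta$ runs over the irreducible curves in $C\times C$ that meet $\Delta$. Thus $\eps_\Delta(C)$ is small when $C$ has a correspondence with many fixed points relative to its degree. Lazarsfeld obtains \eqref{laz} from the inequality $\eps(\theta)\leq\eps_\Delta(C)$. Our first result reverses this inequality.

\begin{theorem}\label{A}
Let $C$ be any smooth curve of genus $g\geq2$. Then either $\eps(\theta)=\eps_\Delta(C)$, or both
$$\eps_\Delta(C)<16(\eps(\theta)+1)\qquad\text{and}\qquad\gon(C)<256(\eps(\theta)+1)^2.$$
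In particular, $\frac1{32}\eps_\Delta(C)\leq\eps(\theta)\leq\eps_\Delta(C)$ for every $C$.
\end{theorem}

The last assertion uses Nakamaye's bound $\eps(\theta)\geq1$ \cite{Nak}. Our second result removes the exception in large genus.

\begin{theorem}\label{B}
For every $K$ there is $g_0(K)$ such that every curve of genus $g\geq g_0(K)$ with $\eps(\theta)\leq K$ satisfies $\eps(\theta)=\eps_\Delta(C)$.
\end{theorem}

We do not prove that equality holds for every curve, and we know no example where it fails. The two theorems give the following converse to \eqref{laz}. Bielliptic curves show that correspondences other than those of pencils have to be taken into account.

\begin{theorem}\label{C}
\begin{enumerate}
\item In a sequence of curves with $g\to\infty$, the numbers $\eps(\theta)$ are bounded if and only if there are irreducible correspondences $D\neq\Delta$ with $D\cdot F$ bounded and $(D\cdot\Delta)/g$ bounded away from zero.
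\item If $\End(J)=\Z$ and $k=\gon(C)$, then $\frac1{16}\sqrt k-1<\eps(\theta)<k$.
\item For every $K$ there is $g_1(K)$ such that, if $\End(J)=\Z$, $g\geq g_1(K)$ and $\eps(\theta)\leq K$, then
$$\eps(\theta)=\frac{gk}{g+k-1}\qquad\text{and}\qquad k=\lceil\eps(\theta)\rceil .$$
\end{enumerate}
\end{theorem}

The exponent $1/2$ in (2) is optimal, since a very general curve has $k\geq g/2$ and $\eps(\theta)\leq\sqrt g$. We single out three more consequences.

\textbf{1. Jets and Gauss-Wahl maps.} The $p$-jets separation threshold of $\theta$ lies between $(p+1)/\eps_\Delta(C)$ and $32(g+p)/\eps_\Delta(C)$. In the situation of Theorem \ref{C}(3), the gonality of $C$ can be read from the surjectivity thresholds of the Gauss-Wahl maps of $J$ (Corollary \ref{jets}). For hyperelliptic curves a statement of this kind was observed in \cite{Alv24}.

\textbf{2. Injectivity radius.} If $r_C$ is the hyperbolic injectivity radius of $C$, then $\eps(\theta)>\frac1{16}\cosh(r_C/2)-1$ (Corollary \ref{hyp}).

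\textbf{3. Prym varieties.} The Seshadri constant of a Prym variety is comparable with the diagonal constant of the covering curve (Corollary \ref{prym}).

The proofs start from an observation of Debarre \cite[Lemma 1]{Deb}: a curve whose degree is small relative to its multiplicity lies in every sufficiently singular divisor of a given class. His lower bound for Jacobians combines it with the theorem of Welters \cite{We} that, for $g\geq5$, the members of $|2\Theta|$ of multiplicity at least four at the origin cut out $C-C$. We prove a version of that theorem for every multiplicity, for the numerical class $2\theta$. Write $W_a-W_a\subset J$ for the set of differences of two effective divisors of degree $a$.

\begin{theorem}\label{D}
Let $a\geq0$, and assume that $\eps_\Delta(C)\geq16(a+1)$ or that $\gon(C)\geq256(a+1)^2$. Then every $z\in J\setminus(W_a-W_a)$ is avoided by an effective divisor of class $2\theta$ with multiplicity at least $2a+2$ at the origin.
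\end{theorem}

The divisors come from rank two bundles with many sections. Such bundles were used for this purpose, in low multiplicity, by Pauly-Previato \cite{PP}. The main new point is Theorem \ref{mult}, a statement in the spirit of Kneser's addition theorem: a single relation in the multiplication map of two general line bundles with few sections forces $\eps_\Delta(C)$ to be small.

Section 2 collects the intersection theory and the theta divisors that we need. Section 3 studies multiplication maps. Theorems \ref{D} and \ref{A} are proved in Section 4, and Theorem \ref{B} in Section 5. Section 6 contains Theorem \ref{C} and the other applications, and Section 7 lists some open questions.

\section{Preliminaries}

We identify $J$ with $\Pic^0(C)$ and write $P_i=\Pic^{g-1+i}(C)$. For $i\geq0$, a general $M\in P_i$ has $h^0(M)=i$ and $h^1(M)=0$. For an irreducible curve $\Gamma\subset J$ through the origin we put $\rho(\Gamma)=(\theta\cdot\Gamma)/\mult_0\Gamma$, so that $\eps(\theta)=\inf_\Gamma\rho(\Gamma)$. Throughout, $t$ stands for $\eps_\Delta(C)$.

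We will use the Castelnuovo-Severi inequality: a curve that maps birationally onto its image in $Y_1\times Y_2$, with degree $k_i$ over $Y_i$, has genus at most $k_1g(Y_1)+k_2g(Y_2)+(k_1-1)(k_2-1)$.

\subsection{The diagonal constant}

Let $p_1,p_2$ be the projections of $C\times C$. For a divisor $D$, let $D_0$ be the component of its class orthogonal to the fibres of $p_1$ and $p_2$. The intersection form is negative definite on such classes, and $\Delta_0^2=-2g$. The class
\begin{equation}\label{H}
H:=\delta^*\theta-t\Delta\equiv(g-1)F-(t-1)\Delta\equiv(g-t)F-(t-1)\Delta_0
\end{equation}
is nef, and $H\cdot\Delta=(2g-2)t$. We have $t>1$ because $F$ is ample, and $t\leq\sqrt g$ because $H^2\geq0$. Since $\delta^{-1}(0)=\Delta$ as schemes, $\eps(\theta)\leq t$.

Let $\pi:C\to Y$ have degree $k\geq2$, with $Y$ of genus $h$. The reduced divisor $C\times_YC-\Delta$ has intersection $2(k-1)$ with $F$ and $2g-2-k(2h-2)$ with $\Delta$. If the latter number is positive, intersecting with $H$ gives
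\begin{equation}\label{cover}
t\leq1+\frac{(k-1)(g-1)}{g-1-k(h-1)}.
\end{equation}
For $h=0$ the right hand side is $gk/(g+k-1)$. In particular, $t<\gon(C)$.

\begin{lemma}\label{attained}
If $t^2\leq g/2$, then the infimum in \eqref{formula} is attained by a curve $D$ with $D\cdot F\leq4(t-1)^2$.
\end{lemma}

\begin{proof}
Let $D\neq\Delta$ be irreducible, and put $d=D\cdot F$ and $m=D\cdot\Delta>0$. Suppose that $s=1+(g-1)d/m$ is less than $\sqrt g$. Then $D$ is not a fibre, since fibres have $s=g$. One of the projections of $D$ has degree at least $d/2$, so adjunction and Hurwitz give $D^2+(2g-2)d\geq(g-1)d$. Hence $-D_0^2\leq d^2/2+(g-1)d$, and the Hodge index theorem yields
$$(m-d)^2=(\Delta_0\cdot D_0)^2\leq gd^2+2g(g-1)d .$$
Substituting $m-d=d(g-s)/(s-1)$ we get $d(g-s^2)\leq2g(s-1)^2$. So $d$ and $m$ take finitely many values when $s$ is close to $t$, and the lemma follows.
\end{proof}

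\subsection{Families of divisors}

Let $T$ be a smooth connected projective curve. We identify a morphism $u:T\to C$ with its graph in $T\times C$, and write $|u|$ for its degree. Then $u\cdot v=\deg(u,v)^*\cO(\Delta)$ and $u^2=-(2g-2)|u|$. If a divisor $E$ on $T\times C$ has degrees $e$ and $e'$ on the two families of fibres, then $E^2\leq2ee'$ by the Hodge index theorem. Applied to two morphisms $f,f':T\to Y$, where $Y$ has any genus $h$, this gives
\begin{equation}\label{ff}
f\cdot f'\leq(h+1)(|f|+|f'|).
\end{equation}

A line bundle $\cL$ on $T\times C$ of degree zero on the fibres $\{P\}\times C$ defines a morphism $z:T\to J$. By Grothendieck-Riemann-Roch, $\deg z^*\theta=-\cL^2/2$. If $z(T)=\Gamma$ is a curve through the origin and the scheme $z^{-1}(0)$ has length $m$, then
\begin{equation}\label{ratio}
\rho(\Gamma)=-\cL^2/2m .
\end{equation}

The next lemma extends the nefness of $H$ from pairs of points to pairs of divisors.

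\begin{lemma}\label{families}
Let $D=\sum_{i=1}^au_i$ and $D'=\sum_{j=1}^av_j$, where $a\geq1$ and $u_i\neq v_j$ for all $i,j$. Suppose that $D$ and $D'$ coincide on $Z\times C$, for a subscheme $Z\subset T$ of length $m$. Put $\ell=-(D-D')^2/2$ and $S=\sum|u_i|+\sum|v_j|$. Then:
\begin{enumerate}
\item if $a\leq t$, then $\ell\geq tm$;
\item in any case, $\ell\geq2am-2aS$.
\end{enumerate}
\end{lemma}

\begin{proof}
Put $X=D\cdot D'$. The restriction of each $u_i$ to $Z$ factors through $D'$, so $X\geq am$. Since $\ell=2X-(D+D')^2/2$ and $(D+D')^2\leq4aS$, we get (2).

For (1), write $\ell=(g-1)S+X-X'$, where $X'=\sum_{i<i'}u_i\cdot u_{i'}+\sum_{j<j'}v_j\cdot v_{j'}$. As $H$ is nef, $(t-1)\,u\cdot v\leq(g-1)(|u|+|v|)$ for all $u,v$. Summing,
$$(t-1)X'\leq(a-1)(g-1)S,\qquad(t-1)X\leq a(g-1)S .$$
Therefore, using $a\leq t$,
$$(t-1)\ell\geq(t-a)(g-1)S+(t-1)X\geq(t-1)\frac ta X\geq(t-1)tm.\qedhere$$
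\end{proof}

\subsection{Theta divisors of vector bundles}

Let $E$ be a vector bundle of rank $r$ on $C$ with $\chi(E)=0$. The locus $\Theta_E=\{z\in J:h^0(E\otimes z)\neq0\}$ is either $J$ or an effective divisor of class $r\theta$ (see \cite{Ray}). It is locally defined by a determinant, so $\mult_0\Theta_E\geq h^0(E)$.

For line bundles $M,N$ on $C$ we write
$$\mu_{M,N}:H^0(M)\otimes H^0(N)\longrightarrow H^0(M\otimes N)$$
for the multiplication map.

\begin{lemma}\label{extension}
Let $z\in J$ and $M,N\in P_n$, with $n\geq1$. Assume that $M$, $N$, $M\otimes z$ and $N\otimes z^{-1}$ are nonspecial. Let $e\in H^0(M\otimes N)^\vee$ be such that $e\circ\mu_{M,N}=0$ and the bilinear form $e\circ\mu_{M\otimes z,N\otimes z^{-1}}$ is nondegenerate. Then there is an effective divisor of class $2\theta$ that avoids $z$ and has multiplicity at least $n$ at the origin.
\end{lemma}

\begin{proof}
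By Serre duality, $e$ defines an extension
$$0\to\omega_C\otimes N^{-1}\to E\to M\to0,$$
and $\chi(E)=0$. For $w\in\{0,z\}$, the space $H^0(E\otimes w)$ is the kernel of the coboundary $H^0(M\otimes w)\to H^0(N\otimes w^{-1})^\vee$. This coboundary is the form $e\circ\mu_{M\otimes w,N\otimes w^{-1}}$. So $h^0(E)=n$ and $h^0(E\otimes z)=0$, and we take $\Theta_E$.
\end{proof}

\section{Multiplication of general line bundles}

In this section we study the following condition.

\begin{definition}
The curve $C$ satisfies $(I_n)$ if $\mu_{M,N}$ is injective for general $M,N\in P_n$.
\end{definition}

Subtracting general points, we see that $(I_n)$ implies injectivity for general $(M,N)\in P_i\times P_j$ whenever $i,j\leq n$.

\begin{theorem}\label{mult}
If $C$ does not satisfy $(I_n)$, then $\eps_\Delta(C)<2n$ and $\gon(C)<4n^2$.
\end{theorem}

We first describe how spaces of sections grow when general points are added to $M$ and $N$. Fix a vector bundle $\cR$ on $C\times C$, and put
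$$K(M,N)=H^0(C\times C,\cR\otimes(M\boxtimes N)).$$
Let $\cR(M,N)\subseteq\cR$ be the saturation of the subsheaf generated by these sections. For general $(M,N)\in P_i\times P_j$, write
$$\kappa(i,j)=\dim K(M,N),\qquad r(i,j)=\operatorname{rk}\cR(M,N),\qquad s(i,j)=\kappa(i,j)-\kappa(i-1,j).$$

\begin{lemma}\label{growth}
\begin{enumerate}
\item The functions $r$ and $s$ are nondecreasing in both variables, and $s(i,j)\geq s(i,j-1)+r(i,j)$.
\item For $u\geq1$ we have $\kappa(i+u-1,j+u-1)\geq r(i,j)u^2$.
\item If $r(i,j)=r(i+1,j+1)$, then $\cR(M,N)$ does not depend on the general pair $(M,N)\in P_i\times P_j$.
\end{enumerate}
\end{lemma}

\begin{proof}
If $(M,N,x,y)$ is general, then so are $(M(\pm x),N)$ and $(M,N(\pm y))$. The spaces $K(M(-x),N)$ and $K(M,N(-y))$ are contained in $K(M,N)$, so $r$ is nondecreasing.

The number $s(i,j)$ is the dimension of the restriction of $K(M,N)$ to a general fibre $\{x\}\times C$. This restriction contains that of $K(M(-x'),N)$ for $x'\neq x$, so $s$ is nondecreasing in $i$. Its evaluation at a general point $(x,y)$ has rank $r(i,j)$ and kills the restriction of $K(M,N(-y))$. This proves (1). Summing first in $j$ and then in $i$ gives (2).

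For (3), take general points $x,x',y,y'$. Both $\cR(M,N)$ and $\cR(M(x-x'),N(y-y'))$ are contained in $\cR(M(x),N(y))$. All three are saturated of the same rank, so they are equal. Repeating this $g$ times, we reach a general pair independent of $(M,N)$.
\end{proof}

We also need a version on $C$, which gives the degree of the subsheaf.

\begin{lemma}\label{onevar}
Let $\cE$ be a vector bundle on $C$, and let $\varphi(u)=h^0(\cE\otimes M)$ for general $M\in P_u$. Suppose that
$$\varphi(i+1)-\varphi(i)=\varphi(i)-\varphi(i-1)=s.$$
Then there is a subbundle $\cS\subseteq\cE$ of rank $s$ with the following properties, for general $M\in P_i$. The space $H^0(\cE\otimes M)$ equals $H^0(\cS\otimes M)$ and generically generates $\cS\otimes M$, and $H^1(\cS\otimes M)=0$. In particular, $\deg\cS=\varphi(i)-si$.
\end{lemma}

\begin{proof}
For general $M\in P_u$, the sections of $\cE\otimes M$ generically generate a subbundle of $\cE$ of rank $\varphi(u)-\varphi(u-1)$. This rank is $s$ for $u=i$ and for $u=i+1$. As in Lemma \ref{growth}(3), the subbundle is then a fixed $\cS$, the same for both values of $u$.

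For general $M\in P_i$ and $x\in C$ we get $h^0(\cS\otimes M(x))=h^0(\cS\otimes M)+s$. By Riemann-Roch and Serre duality, every section of $\omega_C\otimes(\cS\otimes M)^\vee$ vanishes at the general point $x$. So $H^1(\cS\otimes M)=0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{mult}]
We take $\cR=\cO(-\Delta)$. Then $K(M,N)=\ker\mu_{M,N}$, the function $\kappa$ is symmetric, and $r(i,j)=1$ for $i,j\geq n$. The plan is to find a range where the base divisor of $K(M,N)$ is fixed, and to bound its class.

\emph{Step 1: a stable range.} For $i,j\geq n$ put $q(i,j)=j-s(i,j)$. By Lemma \ref{growth}(1), this function is nonincreasing in both variables and is at most $n-1$. It is at least $1$, because the restriction of $K(M,N)$ to $\{x\}\times C$ lies in $H^0(N(-x))$. So the $n$ numbers $q(i,i-1)$, for $n+1\leq i\leq2n$, form a nonincreasing sequence in $\{1,\dots,n-1\}$. Two consecutive ones must be equal. We fix $i$ with $n<i<2n$ such that $q(i,i-1)=q(i+1,i)$. Then the function takes a single value $q$ on $\{i,i+1\}\times\{i-1,i\}$.

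Let $N\in P_i$ and $y\in C$ be general, and put $\cE_N=\ker(H^0(N)\otimes\cO_C\to N)$. Thus $K(M,N)=H^0(\cE_N\otimes M)$. Lemma \ref{onevar} applies to $\cE_N$ and to $\cE_{N(-y)}$. It gives subbundles
$$\cS_{N(-y)}\subset\cS_N\subset H^0(N)\otimes\cO_C$$
of ranks $i-q-1$ and $i-q$, with
\begin{equation}\label{degS}
\deg\cS_N=\kappa(i,i)-i(i-q),\qquad\deg\cS_{N(-y)}=\kappa(i,i-1)-i(i-q-1).
\end{equation}
Since $\kappa(i,i)-\kappa(i,i-1)=s(i,i)=i-q$ by symmetry, the two degrees differ by $-q$.

\emph{Step 2: the gonality.} The fibre of $\cS_N$ at $x$ is a nonzero subspace of $H^0(N(-x))$, so it varies with $x$. Hence $\det\cS_N^\vee$ defines a nonconstant morphism. By \eqref{degS} its degree is less than $i^2$, so $\gon(C)<4n^2$.

\emph{Step 3: the base divisor.} Evaluation at $y$ gives a nonzero map $\cS_N\to\cO_C$. Its kernel is a subbundle of rank $i-q-1$ containing $\cS_{N(-y)}$, so the two are equal. The image therefore has degree $-q$.

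Consider the divisorial part of the zero scheme of the evaluation map $p_1^*\cS_N\to p_2^*N$. It contains no fibre $\{x\}\times C$. Remove from it the fibres of $p_2$, and call the result $B_N$. We have just shown that $B_N$ has degree $q$ on the general curve $C\times\{y\}$.

For general $M\in P_i$, the space $K(M,N)$ generically generates $\cS_N\otimes M$. So $B_N$ is obtained by removing all fibres from the fixed divisor of $K(M,N)\subset H^0(M\boxtimes N)$. This description shows that the divisor is independent of $M$, and by symmetry it is also independent of $N$. We obtain a fixed divisor $B\geq\Delta$, without fibre components, with
$$B\equiv qF+B_0 .$$

\emph{Step 4: the class of $B$.} Let $B_x$ be the divisor of degree $q$ cut by $B$ on $\{x\}\times C$. Special line bundles have codimension at least $i-q+1\geq2$ in $P_{i-q}$. So, for general $N$, the bundle $N(-B_x)$ is nonspecial for every $x\in C$. It follows that $R^1p_{1*}(p_2^*N(-B))=0$, and that $p_{1*}(p_2^*N(-B))$ is a subsheaf of $H^0(N)\otimes\cO_C$ of rank $i-q$. It contains the subbundle $\cS_N$, so it equals $\cS_N$. By Riemann-Roch on $C\times C$,
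$$(i-q)^2+\tfrac12B_0^2=\chi((M\boxtimes N)(-B))=\chi(\cS_N\otimes M)=\kappa(i,i)\geq0 .$$
The Hodge index theorem now gives $|\Delta_0\cdot B_0|\leq2\sqrt g\,(i-q)$.

The inequality $t\leq\sqrt g$ is equivalent to $(t-1)\sqrt g\leq g-t$. As $H$ is nef and $B-\Delta$ is effective, \eqref{H} yields
$$(2g-2)t=H\cdot\Delta\leq H\cdot B\leq2q(g-t)+2(t-1)\sqrt g\,(i-q)\leq2i(g-t).$$
Hence $t\leq i<2n$.
\end{proof}

\section{Base loci of singular divisors}

We now construct the divisors of Theorem \ref{D} and deduce Theorem \ref{A}. By Theorem \ref{mult}, either hypothesis of Theorem \ref{D} implies $(I_{8a+8})$. So that theorem follows from the next statement.

\begin{prop}\label{welters}
Assume that $C$ satisfies $(I_{8a+8})$, and let $z\notin W_a-W_a$. Then some effective divisor of class $2\theta$ avoids $z$ and has multiplicity at least $2a+2$ at the origin.
\end{prop}

\begin{proof}
Put $n=2a+2$, so that $(I_{4n})$ holds. The line bundle $\zeta=z\boxtimes z^{-1}$ is trivial on $\Delta$. We apply the notation of Section 3 to the rank two bundle
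$$\cR=\ker(\cO\oplus\zeta\to\cO_\Delta),$$
where the map is the difference of the two restrictions. Write $\mu=\mu_{M,N}$ and $\mu'=\mu_{M\otimes z,N\otimes z^{-1}}$, and put $V=H^0(M\otimes z)$ and $W=H^0(N\otimes z^{-1})$. Then $K(M,N)$ consists of the pairs $(R,R')$ with $\mu(R)=\mu'(R')$. For general $(M,N)\in P_i\times P_j$ with $i,j\leq4n$, both $\mu$ and $\mu'$ are injective. So both projections of $K(M,N)$ are injective, and the image of the second one is
$$K'=(\mu')^{-1}(\operatorname{Im}\mu)\subseteq V\otimes W .$$

Take general $M,N\in P_n$. It suffices to find a nondegenerate bilinear form on $V\times W$ that vanishes on $K'$. Indeed, $(V\otimes W)/K'$ embeds in the cokernel of $\mu$, so such a form extends to a functional $e$ as in Lemma \ref{extension}. We may assume that $K'\neq0$, so that $r(n,n)\geq1$.

If $r(n+1,n+1)=2$, then Lemma \ref{growth}(2) with $u=3n$ gives $\kappa(4n,4n)\geq18n^2$. But $\kappa(4n,4n)\leq16n^2$, because the second projection is injective. So $r(n,n)=r(n+1,n+1)=1$. By Lemma \ref{growth}(3), there is a nonzero rational section $f$ of $\zeta$, \emph{independent of $(M,N)$}, such that $R'=fR$ for all $(R,R')\in K(M,N)$. Every element of $K'$ therefore vanishes on the divisor of zeros $Z$ of $f$.

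Suppose first that a component of $Z$ dominates both factors. Choose $n$ general points $(x_l,y_l)$ on it. The evaluations at the $x_l$ form a basis of $V^\vee$, and those at the $y_l$ form a basis of $W^\vee$. So $\sum_l\mathrm{ev}_{x_l}\otimes\mathrm{ev}_{y_l}$ is a nondegenerate form, and it vanishes on $K'$.

Otherwise $Z=p_1^*D_1+p_2^*D_2$ for effective divisors $D_1,D_2$ on $C$. Restricting $f$ to general fibres, we get rational sections of $z$ and $z^{-1}$ with divisors of zeros $D_1$ and $D_2$. As $z\notin W_a-W_a$, both have degree at least $a+1=n/2$. Now
$$K'\subseteq H^0(M\otimes z(-D_1))\otimes H^0(N\otimes z^{-1}(-D_2)).$$
The divisors $D_1,D_2$ are fixed and $M,N$ are general, so each factor has dimension at most $n/2$. There is a nondegenerate form on $V\times W$ for which these two subspaces are orthogonal.
\end{proof}

\begin{proof}[Proof of Theorem \ref{A}]
Suppose that $\eps(\theta)<t$, and put $a=\lfloor\eps(\theta)\rfloor$. By Theorem \ref{mult}, it is enough to show that $(I_{8a+8})$ fails. Assume that it holds, and choose a curve $\Gamma$ with $\rho(\Gamma)<\min(t,a+1)$.

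We have $2\theta\cdot\Gamma<(2a+2)\mult_0\Gamma$. So $\Gamma$ lies in every effective divisor of class $2\theta$ with multiplicity at least $2a+2$ at the origin. By Proposition \ref{welters}, $\Gamma\subset W_a-W_a$.

Choose a curve in $C^a\times C^a$ that dominates $\Gamma$, and let $T$ be its normalization. After cancelling common terms, the map $z:T\to\Gamma$ is given by $\cO(D-D')$, where $D$ and $D'$ are sums of $a'$ graphs, $1\leq a'\leq a$, with no common component. Note that $a'<t<\gon(C)$.

Let $Z=z^{-1}(0)$, of length $m$. The bundles $\cO(D)$ and $\cO(D')$ are isomorphic on $Z\times C$. On each closed fibre $\cO(D)$ has a one-dimensional space of sections, as $a'<\gon(C)$. Hence $H^0(Z\times C,\cO(D))$ has length at most $m$, and it is generated over $\cO_Z$ by the section defining $D$. It follows that $D$ and $D'$ coincide on $Z\times C$. Lemma \ref{families}(1) and \eqref{ratio} give $\rho(\Gamma)\geq t$, a contradiction.
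\end{proof}

\section{Curves of large genus}

This section is devoted to Theorem \ref{B}. After Theorem \ref{A}, only curves of bounded gonality remain. We will remove from $\Gamma$ the part that comes from a curve of bounded genus, and apply Lemma \ref{families} to the rest.

Suppose that the theorem is false. Then there is a sequence of curves $C$ with $g\to\infty$, $\eps(\theta)\leq K$ and $\eps(\theta)<t$. We omit the index, pass to subsequences freely, and discard finitely many terms when needed. The word ``bounded'' and the symbols $O(\cdot)$, $o(\cdot)$ refer to this sequence. By Theorem \ref{A}, both $t$ and $\gon(C)$ are bounded.

In particular, along a subsequence there are maps $\pi:C\to Y$ of constant degree $k$ onto curves of constant genus $h$. Among all subsequences and all such maps, we choose one with $k$ minimal. Then $k\geq2$, and no subsequence admits factorizations $C\to Y'\to Y$ with $Y'\neq Y$ of bounded genus.

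Passing to a subsequence, we may also assume that for each component $G\neq\Delta$ of $C\times_YC$ the number $G\cdot\Delta$ either is bounded or tends to infinity. In the second case we call $G$ \emph{heavy}.

\begin{lemma}\label{base}
\begin{enumerate}
\item Rational functions of bounded degree on $C$ are pulled back from $Y$. For line bundles $L$ of bounded degree on $Y$, we have $H^0(C,\pi^*L)=H^0(Y,L)$. The map $\pi^*:JY\to J$ is injective.
\item Any two points of a general fibre of $\pi$ are joined by a chain in which consecutive points form a pair lying on a heavy component.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) If $\phi$ has bounded degree, then the field $\mathbb C(Y)(\phi)$ has bounded genus by the Castelnuovo-Severi inequality. So it equals $\mathbb C(Y)$. If $\pi^*L$ has a nonzero section, then $\deg L\geq0$, and $L$ has a rational section with a bounded number of zeros and poles. The quotient of the two sections has bounded degree, which proves the second claim. The third is the case $\deg L=0$.

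(2) The equivalence relation generated by the heavy components is invariant under monodromy. So it is $C\times_{Y'}C$ for an intermediate curve $Y'$. The number
$$\Delta\cdot(C\times_YC-C\times_{Y'}C)=\deg(C\to Y')\cdot\deg\operatorname{Ram}(Y'\to Y)$$
is bounded, since only components that are not heavy contribute. So $Y'$ has bounded genus, and $Y'=Y$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{B}]
For each term of the sequence, choose $\Gamma$ with $\rho:=\rho(\Gamma)<t$.

\emph{Step 1: a parametrization of $\Gamma$.} Let $A$ be the $\lceil t\rceil$-th power of a pencil of degree $\gon(C)$. It has bounded degree and more than $t$ sections, and it is pulled back from $Y$ by Lemma \ref{base}(1). For every effective $E$ of degree $g-1-\deg A$, the theta divisor of $A(E)$ has multiplicity greater than $\rho$ at the origin, so it contains $\Gamma$. If $h^0(A\otimes z)=0$, then $h^0(A(E)\otimes z)=0$ for general $E$. Hence $A\otimes z$ is effective for every $z\in\Gamma$.

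There is thus a finite map $z:T\to\Gamma$ from a smooth curve, given by a line bundle $\cL=\cO(\sum u_i)\otimes A^{-1}$ on $T\times C$, with a bounded number of morphisms $u_i:T\to C$. After a base change, we may assume that each nonconstant $\pi\circ u_i$ has $k$ distinct lifts to $C$. Put $\ell=-\cL^2/2$ and $Z=z^{-1}(0)$, and let $m$ be the length of $Z$. Then $\ell=\rho m$.

We also write $\pi$ for the map $T\times C\to T\times Y$. For $f:T\to Y$, let $\lambda_f$ be the sum of those $u_i$ with $\pi\circ u_i=f$, and let $d_f$ be the number of its terms. Let $\Phi$ be the finite set of those $f$ for which $\lambda_f$ is not an integer multiple of $\pi^*f$. Then
$$\cL\simeq\cO\Big(\sum_{f\in\Phi}\lambda_f\Big)\otimes\pi^*\cN^{-1},$$
where $\cN$ is a line bundle on $T\times Y$ of bounded degree on the fibres $\{P\}\times Y$. Put $x=\sum_{f\in\Phi}|f|$.

\emph{Step 2: $x>0$.} Otherwise $\Gamma$ lies in a translate of $\pi^*JY$. As it contains the origin, it lies in $\pi^*JY$, and $h\geq1$. The embedding $\pi^*$ pulls $\theta$ back to $k\theta_Y$, so $\rho\geq k\,\eps(\theta_Y)$. If $h=1$, then $\rho\geq k\geq t$ by \eqref{cover}. If $h\geq2$, then $\eps(\theta_Y)\geq4/3$ by \cite{St}, \cite{BSz} and \cite[Theorem 7]{Deb}, while $t\leq k+o(1)$ by \eqref{cover}. Both cases contradict $\rho<t$.

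\emph{Step 3: $m/x\to\infty$.} Put $\Lambda_f=k\lambda_f-d_f\pi^*f$ and $\Lambda=\sum_{f\in\Phi}\Lambda_f$. Then $\pi_*\Lambda=0$, and $\cL^k(-\Lambda)$ is the pullback of a bundle of degree zero on the fibres $\{P\}\times Y$. Such a pullback is orthogonal to $\Lambda$ and has nonpositive square. So
\begin{equation}\label{orth}
k^2\ell\geq-\Lambda^2/2 .
\end{equation}
If $u,u'$ lift $f\neq f'$, then $0\leq u\cdot u'\leq f\cdot f'$. So $\Lambda_f\cdot\Lambda_{f'}=O(x)$ by \eqref{ff}. If $f$ is constant, then $\Lambda_f^2=0$.

If $f\in\Phi$ is nonconstant, write $\Lambda_f=\sum c_\alpha v_\alpha$, where $v_1,\dots,v_k$ are its lifts. The $c_\alpha$ are bounded integers, not all equal. Since $v_\alpha\cdot\pi^*f=f^2=(2-2h)|f|$, we have
$$-\Lambda_f^2=\sum_{\alpha<\beta}(c_\alpha-c_\beta)^2\,v_\alpha\cdot v_\beta+(2h-2)|f|\sum_\alpha c_\alpha^2 .$$
By Lemma \ref{base}(2), for some pair with $c_\alpha\neq c_\beta$ the morphism $(v_\alpha,v_\beta)$ maps $T$ onto a heavy component $G$. Its degree over $G$ is at least $|f|/k^2$, so $v_\alpha\cdot v_\beta\geq(G\cdot\Delta)|f|/k^2$. Summing over $f$, we get $-\Lambda^2/x\to\infty$. The claim follows from \eqref{orth}, as $\ell=\rho m$ and $\rho$ is bounded.

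\emph{Step 4: $k$ divides $d_f$ for every $f\in\Phi$.} The bundle $\cL$ is trivial on $Z\times C$. So on this scheme $\sum_{f\in\Phi}\lambda_f$ is the divisor of a section of $\pi^*\cN$. By Lemma \ref{base}(1), the bundle $\cN\otimes(\pi_*\cO_C/\cO_Y)$ has no sections on the closed fibres $\{P\}\times Y$. Hence it has none on $Z\times Y$, and our section is a pullback. Thus there is an effective relative divisor $E$ on $Z\times Y$ such that, over $Z$,
\begin{equation}\label{overZ}
\sum_{f\in\Phi}\lambda_f=\pi^*E,\qquad\text{and, taking norms,}\qquad\sum_{f\in\Phi}d_ff=kE .
\end{equation}

Suppose that $d=d_{f_0}$ is not divisible by $k$, for some $f_0\in\Phi$. Fix $P\in Z$, and let $m_P$ be the length of $Z$ at $P$. Choose coordinates $(s,w)$ at $(P,f_0(P))$, with $s$ a parameter on $T$ and $f_0=\{w=0\}$. The other $f\in\Phi$ through this point have equations $w=\phi_f(s)$. Put $c_P=\sum d_f\ord\phi_f$. By \eqref{overZ}, there is a monic polynomial $\Psi\in\mathbb C[[s]][w]$ with
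$$Q:=w^d\prod_f(w-\phi_f)^{d_f}\equiv\Psi^k\pmod{s^{m_P}} .$$
Let $\nu_r$ be the monomial valuation with $\nu_r(s)=1$ and $\nu_r(w)=r$. For $r>c_P$ we have $\nu_r(Q)=c_P+dr$. If $m_P>(d+1)c_P$, then $\nu_r(Q)<m_P$ on an interval of such $r$, and there $\nu_r(Q)=k\nu_r(\Psi)$. But $\nu_r(\Psi)$ is piecewise linear in $r$ with integer slopes, so this would force $k\mid d$. Hence $m_P\leq(d+1)c_P$ for every $P$. Summing over $P$,
$$m\leq(d+1)\sum_{f\in\Phi,\ f\neq f_0}d_f\,(f\cdot f_0)=O(x),$$
which contradicts Step 3.

\emph{Step 5: conclusion.} A monic polynomial over a $\mathbb C$-algebra is determined by its $k$-th power. So \eqref{overZ} gives $E=\sum(d_f/k)f$ over $Z$. Write
$$\sum_{f\in\Phi}\Big(\lambda_f-\frac{d_f}k\pi^*f\Big)=D-D',$$
where $D$ and $D'$ are sums of $a$ graphs with no common component. The number $a$ is positive and bounded, and the sum of the degrees of these graphs is $O(x)$. By \eqref{overZ}, the divisors $D$ and $D'$ coincide on $Z\times C$. As $k(D-D')=\Lambda$, inequality \eqref{orth} reads $\ell\geq-(D-D')^2/2$.

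If $a\leq t$, Lemma \ref{families}(1) gives $\rho\geq t$. If $a>t$, Lemma \ref{families}(2) and Step 3 give $\rho\geq2a-o(1)>t$. Both conclusions contradict the choice of $\Gamma$.
\end{proof}

\section{Gonality and other applications}

We begin with the converse to Lazarsfeld's inequality.

\begin{proof}[Proof of Theorem \ref{C}]
(1) Correspondences as in the statement bound $t$, and hence $\eps(\theta)$, by \eqref{formula}. Conversely, if $\eps(\theta)$ is bounded, then so is $t$ by Theorem \ref{A}. For large $g$, Lemma \ref{attained} gives a curve $D$ with $D\cdot F$ bounded and $D\cdot\Delta=(g-1)(D\cdot F)/(t-1)$.

(2) The upper bound is contained in \eqref{laz}. We claim that $k<2t^2$; the lower bound then follows from the two alternatives of Theorem \ref{A}. If $t^2>g/2$, the claim holds because $k\leq g$.

Otherwise, take $D$ as in Lemma \ref{attained}, and put $d=D\cdot F$. As $\End(J)=\Z$, there is an integer $b$ such that $\cO(D+b\Delta)$ is a box product of line bundles. Then $D_0=-b\Delta_0$, and
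$$2gb=D\cdot\Delta-d=\frac{d(g-t)}{t-1}.$$
So $1\leq b\leq2(t-1)$. Exchanging the factors if necessary, $D$ cuts on $\{x\}\times C$ a divisor $D_x$ of degree at most $d/2\leq2(t-1)^2$. The divisors $D_x+bx$ are linearly equivalent to each other, vary with $x$, and have degree less than $2t^2$. This proves the claim.

(3) For large $g$ we have $t=\eps(\theta)\leq K$ by Theorem \ref{B}, and $t^2\leq g/2$. Keep the curve $D$ of part (2). Let $\pi:C\to\PP^1$ have degree $k<2K^2$. A proper intermediate curve of $\pi$ would be rational, since $J$ is simple, and this contradicts the minimality of $k$. So $\pi$ does not factor. By the Castelnuovo-Severi inequality, for large $g$ every function of degree less than $2K^2$ is pulled back by $\pi$.

The moving part of $|D_x+bx|$ is therefore composed with $\pi$. For general $x$ this gives $D_x+bx\geq b\,\pi^*\pi(x)$, that is,
$$D\geq b\,(C\times_{\PP^1}C-\Delta).$$
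As $D$ is integral, $b=1$ and $D=C\times_{\PP^1}C-\Delta$. So $t=gk/(g+k-1)$. This number lies strictly between $k-1$ and $k$ once $g>(k-1)^2$.
\end{proof}

Next, let $\beta_p(\theta)$ be the $p$-jets separation threshold and $\mu_p$ the surjectivity threshold of the $p$-th Gauss-Wahl map, as defined in \cite{Alv24}. By Theorem 1.1(3) and Corollary 1.3 of that article,
$$\frac{p+1}{\eps(\theta)}\leq\beta_p(\theta)\leq\frac{g+p}{\eps(\theta)}\qquad\text{and}\qquad\eps(\theta)=1+\lim_{p\to\infty}\frac1{\mu_p((p+2)\theta)}.$$
Together with Theorems \ref{A} and \ref{C}, this gives the following.

\begin{corollary}\label{jets}
For every curve $C$ and every $p\geq0$,
$$\frac{p+1}{\eps_\Delta(C)}\leq\beta_p(\theta)\leq\frac{32(g+p)}{\eps_\Delta(C)}.$$
Under the hypotheses of Theorem \ref{C}(3),
$$\gon(C)=1+\Big\lceil\lim_{p\to\infty}\frac1{\mu_p((p+2)\theta)}\Big\rceil .$$
\end{corollary}

Lower bounds on $C\times C$ can now be transferred to $J$. Give $C$ its metric of curvature $-1$, with injectivity radius $r_C$. Hwang and To \cite{HT} proved that every irreducible curve $D\neq\Delta$ in $C\times C$ has volume at least $8\pi\sinh^2(r_C/4)\,(D\cdot\Delta)$ for the product metric. This volume equals $4\pi(g-1)(D\cdot F)$, so $\eps_\Delta(C)\geq\cosh(r_C/2)$ by \eqref{formula}. Theorem \ref{A} then gives:

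\begin{corollary}\label{hyp}
Every curve satisfies $\eps(\theta)>\frac1{16}\cosh(r_C/2)-1$.
\end{corollary}

For example, the congruence covers of a compact Shimura curve studied in \cite{BuS} have $r_C\geq\frac23\log g-O(1)$. Their Jacobians thus have $\eps(\theta)\geq c\,g^{1/3}$, for a constant $c>0$ depending only on the base curve.

\begin{corollary}\label{prym}
Let $\iota$ be an involution without fixed points on a non-hyperelliptic curve $C$, and let $(P,\xi)$ be its principally polarized Prym variety. Then
$$\tfrac1{64}\eps_\Delta(C)\leq\eps(\xi)\leq2\,\eps_\Delta(C).$$
\end{corollary}

\begin{proof}
As $\theta|_P=2\xi$, we have $2\eps(\xi)\geq\eps(\theta)$, and the lower bound follows from Theorem \ref{A}.

For the upper bound, put $\psi=(1-\iota)\circ\delta:C\times C\to P$. The scheme $\psi^{-1}(0)$ contains $\Delta$. It has no other points, because $x+\iota y\sim y+\iota x$ forces $x=y$ on a non-hyperelliptic curve. So if $D\neq\Delta$ is irreducible and meets $\Delta$, then $\psi(D)$ is a curve, and $\psi^*\xi\cdot D\geq\eps(\xi)(D\cdot\Delta)$. The identity $(1-\iota)^*\theta+(1+\iota)^*\theta\equiv4\theta$ gives $\psi^*\xi\cdot D\leq2\,\delta^*\theta\cdot D$. We conclude by \eqref{formula}.
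\end{proof}

\section{Further questions}

\textbf{1.} Theorems \ref{A} and \ref{B} suggest that the constants in Theorem \ref{A} are an artefact of the method.

\begin{question}
Is $\eps(\theta)=\eps_\Delta(C)$ for every curve of genus at least two?
\end{question}

Our divisors are not enough to settle this. Condition $(I_n)$ forces $n^2\leq g+2n-1$, so it cannot be used when $\eps(\theta)$ is close to $\sqrt g$.

\textbf{2.} A cover of bounded degree with at least $cg$ ramification points gives correspondences as in Theorem \ref{C}(1), by \eqref{cover}. Part (3) of that theorem shows that there are no other sources of bounded Seshadri constants when $\End(J)=\Z$. For double covers, see also the work of Chan \cite{Chan} on the nef cone of the symmetric square.

\begin{question}
Suppose that $\eps(\theta)$ is bounded in a sequence of curves with $g\to\infty$. Do the curves admit maps of bounded degree whose ramification has degree at least $cg$, for a fixed $c>0$?
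\end{question}

By Theorem \ref{A}, this is now a question about the surface $C\times C$ alone.

\end{document}
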